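# Every set of n points in the plane has at most 22.3ⁿ triangulations and 100ⁿ plane graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ points in the plane have at most $22.3^n$ triangulations. The previous bound, $30^n$, was obtained by Sharir and Sheffer in 2009. We also lower the base of the exponential bound from 187.53 to 100 for plane graphs, from 141.07 to 44.7 for spanning trees, from 160.55 to 48.4 for forests, and from 54.543 to 29.6 for spanning cycles. All five results follow from bounds on a single polynomial, which we prove at several arguments by a simultaneous induction.

## 1. Introduction

A *plane graph* on a point set is a graph on those points whose edges are non-crossing straight segments. A *triangulation* is a maximal plane graph. Ajtai, Chvátal, Newborn and Szemerédi [1] proved that $n$ points have only exponentially many plane graphs. The main problem since then has been to find the growth rates.

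Triangulations are the central case, because the best bounds for most other families are derived from them. After several earlier improvements, the base was lowered to 59 by Santos and Seidel [10], to 43 by Sharir and Welzl [14], and to 30 by Sharir and Sheffer [11]. The last paper also shows that its charging scheme cannot go below $28\frac{17}{28}$. The bounds $30^n$ for triangulations and $187.53^n$ for plane graphs are still the records quoted in 2026 [2, 4].

**Theorem 1.** *Every set of $n$ points in the plane, no three collinear, satisfies the bounds in the last column.*

| Crossing-free structures | Previous base | New upper bound |
|---|---|---|
| triangulations | 30 [11] | $22.3^n$ |
| all plane graphs | 187.53 [12] | $100^n$ |
| forests | 160.55 [5] | $48.4^n$ |
| spanning trees | 141.07 [5] | $44.7^n$ |
| spanning cycles | 54.543 [13] | $29.6^n+8^n$ |

The exact growth rates remain open. The best constructions have $\Omega(9.08^n)$ triangulations [9] and $\Omega(42.11^n)$ plane graphs [6].

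**Method.** We build on vertex deletion with degree-dependent weights [10, 14], the flip trees of [14], the dichotomy between sparse and dense graphs in [12], and the use of constrained Delaunay triangulations for counting [8]. There are three new ingredients.

1. We refill the hole left by a deleted vertex in one canonical way, instead of averaging over all ways. The possible reinsertions then have an exact product structure.
2. The same rule partitions the plane graphs on the remaining points into Boolean cubes. This gives a deletion inequality that is strong when few edges are flippable.
3. We prove a second deletion inequality, for triangulations, that is strong when many edges are flippable. Convexity shows that one of the two always applies.

No computer search is used. Every numerical claim is an evaluation of a displayed formula. Logarithms are natural, and computed table entries are rounded up.

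## 2. One polynomial and two deletion inequalities

Call $S$ *framed* if its convex hull is a triangle, no three of its points are collinear, and no four are cocircular. Let $n$ be the number of interior points. We disregard the three hull edges, which cross nothing, so every triangulation has $3n$ edges.

An edge of a triangulation $T$ is *flippable* if its two triangles form a convex quadrilateral. It is *bad* if the circumcircle of one of these triangles encloses the fourth vertex. Bad edges are flippable, and exactly one diagonal of each convex quadrilateral is bad. Let $B(T)$ be the set of bad edges.

We use the constrained Delaunay theorem [7]: *for every plane graph $G$ on $S$ there is exactly one triangulation $T$ with $B(T)\subseteq G\subseteq T$.*

Define
$$h_S(x)=\sum_T x^{|B(T)|},\qquad \beta(x)=\frac{x\,h_S'(x)}{n\,h_S(x)}.$$
Thus $h_S(1)$ counts the triangulations. For $\lambda>0$ and $x=\lambda/(1+\lambda)$, the constrained Delaunay theorem gives
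$$\sum_G\lambda^{|G|}=(1+\lambda)^{3n}h_S(x),\tag{1}$$
where $|G|$ is the number of edges. If $G$ is chosen with probability proportional to $\lambda^{|G|}$, it also gives
$$\mathbb E|G|=\bigl(3x+(1-x)\beta(x)\bigr)n.\tag{2}$$

Flipping exchanges bad edges with flippable edges that are not bad. So a uniformly random triangulation has $2\beta(1)n$ flippable edges on average, and $\beta(1)\le 3/2$.

Finally, $\log h_S(e^u)$ is convex in $u$. Hence $\beta$ is nondecreasing, and
$$h_S(y)\ge h_S(x)\,(y/x)^{n\beta(x)}\qquad(x,y>0).\tag{3}$$

For $n\ge1$ put
$$R(x)=\min_{p\text{ interior}}\ \log\frac{h_S(x)}{h_{S-p}(x)}.$$

**Proposition 2.**
$$R(\tfrac12)\le1.7175+0.967\,\beta(\tfrac12),$$
$$R(\tfrac14)\le0.837+1.53\,\beta(\tfrac14),\qquad R(\tfrac16)\le0.542+1.717\,\beta(\tfrac16).$$

**Proposition 3.** $R(1)\le 3.73-0.75\,\beta(1)$.

These are proved in Sections 4 and 5. We first combine them.

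**Theorem 4.** *Every framed set with $n$ interior points satisfies*
$$h_S(1)\le22.3^n,\quad h_S(\tfrac12)\le12.5^n,\quad h_S(\tfrac14)\le7.4^n,\quad h_S(\tfrac16)\le5.6^n.$$

*Proof.* We use induction on $n$. For $n=0$ we have $h_S=1$. Let
$$s=\frac{\log(22.3/12.5)}{\log2}=0.83511\ldots$$

- If $\beta(\frac12)\le s$, then $R(\frac12)<2.5252<\log12.5$. The bound at $\frac12$ follows by induction.
- If $\beta(1)\ge s$, then $R(1)<3.104<\log22.3$. The bound at $1$ follows by induction.

Since $\beta$ is nondecreasing, at least one of these conditions holds. If the first fails, (3) gives $h_S(\frac12)\le2^{-sn}h_S(1)\le12.5^n$. If the second fails, (3) gives $h_S(1)\le2^{sn}h_S(\frac12)\le22.3^n$. So both bounds always hold.

Next let $s'=\log(12.5/7.4)/\log2=0.75633\ldots$. If $\beta(\frac14)\le s'$, then $R(\frac14)<1.995<\log7.4$. Otherwise (3) gives $h_S(\frac14)\le2^{-s'n}h_S(\frac12)\le7.4^n$.

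The last step is the same, with $s''=\log(7.4/5.6)/\log1.5=0.68739\ldots$ and $0.542+1.717s''<1.7223<\log5.6$. ∎

## 3. A canonical triangulation of a hole

Fix an interior point $p$. The *wedge* of a segment $uv$ is the cone with apex $p$ spanned by $uv$.

A set $X\subseteq S-p$ is a *star* if, in counterclockwise order around $p$, any two consecutive points $u,v$ are less than $\pi$ apart and the triangle $puv$ has no point of $S$ inside. The union of these triangles is a polygon $P(X)$.

Consider a triangulation of $P(X)$ by diagonals. Call the triangle $\Delta$ containing $p$ *central*. The other triangles form three binary trees, possibly empty, attached to the sides of $\Delta$.

The *base* of a non-central triangle is its side leading towards $\Delta$. Since $P(X)$ is star-shaped about $p$, everything cut off by a base lies in the wedge of that base and beyond it. We write the triangle as $(u,q,v)$, in counterclockwise order around $p$, where $uv$ is the base and $q$ is the *apex*. Its left child has base $uq$ and its right child has base $qv$.

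If the triangle and one of its children form a non-convex quadrilateral, its reflex vertex is $q$. This is because both apexes lie on the same side of the line $uv$.

**Lemma 5.** *The polygon $P(X)$ has exactly one triangulation $\tau(X)$ such that*

- **(C1)** *no point of $X$ is inside the circumcircle of the central triangle;*
- **(C2)** *every right child forms a non-convex quadrilateral with its parent.*

The roots of the three trees count as neither left nor right children.

*Proof.* Condition (C1) forces $\Delta$ to be the triangle containing $p$ in the Delaunay triangulation of the point set $X$. Every other point of $X$ lies beyond the side of $\Delta$ whose wedge contains it, so $\Delta\subseteq P(X)$.

It remains to treat a polygon $u=q_0,q_1,\dots,q_m,v$ lying beyond a base $uv$. Apply a projective map that makes the rays from $p$ vertical and directed upwards. The vertices are then ordered from left to right, and $q_1,\dots,q_m$ lie above $uv$.

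In any triangulation of this polygon, let $u=z_0,z_1,\dots,z_k=q_m$ be the neighbours of $v$. Each triangle $(z_i,z_{i+1},v)$ with $i\ge1$ is the right child of the preceding one. So (C2) says that the slopes along $z_0\cdots z_k$ increase. All other $q_i$ lie above this path. The path must therefore be the lower convex hull of $q_0,\dots,q_m$.

Conversely, take this lower hull. The point $v$ lies below the line of its first edge, and hence below the lines of all its edges. So $v$ can be joined to all its vertices. What remains are smaller polygons of the same kind above the hull edges. Their first triangles are left children, on which (C2) imposes nothing. Induction finishes the proof. ∎

Each condition involves only one triangle, its parent and $\Delta$. Two consequences will be used.

- Cutting branches off a canonical triangulation leaves a canonical triangulation.
- Two canonical extensions of $\tau(X)$ across different sides of $P(X)$ can be made simultaneously.

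A *subtree* of a binary tree will always mean a set of nodes closed under taking parents. The empty set is included.

## 4. Proof of Proposition 2

### 4.1 A partition into cubes

For a plane graph $H$ on $S-p$, let $X(H)$ be the set of points $q$ such that $pq$ crosses no edge of $H$. Join $p$ to all of $X(H)$ and extend to a triangulation of $S$. The neighbours of $p$ are then exactly $X(H)$. This shows that $X(H)$ is a star and that no edge of $H$ meets the interior of $P(X(H))$.

Write $\tau_H=\tau(X(H))$. We may add any set $F$ of diagonals of $\tau_H$ to $H$. Doing so hides exactly the vertices cut off by $F$. Thus $\tau_{H\cup F}$ is obtained by cutting $\tau_H$ along $F$.

**Lemma 6.** *The plane graphs on $S-p$ are partitioned into classes of the form*
$$\{H^*\cup F:\ F\text{ a set of diagonals of }\tau_{H^*}\}.$$

*Proof.* Write $H\to H-e$ if $e\in H$ is a diagonal of $\tau_{H-e}$. In that case $e$ is a side of $P(X(H))$, and $\tau_{H-e}$ extends $\tau_H$ across $e$.

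Suppose $H\to H-e$ and $H\to H-f$ with $e\ne f$. The wedges of $e$ and $f$ have disjoint interiors, so
$$X(H-e-f)=X(H-e)\cup X(H-f).$$
Making both extensions of $\tau_H$ therefore gives $\tau_{H-e-f}$. Hence $H-e\to H-e-f$ and $H-f\to H-e-f$. By induction on $|H|$, all maximal sequences of moves from $H$ end at the same graph $H^*$.

The triangulation $\tau_H$ only grows along such a sequence, so every removed edge is a diagonal of $\tau_{H^*}$.

Conversely, let $F$ be a nonempty set of diagonals of $\tau_{H^*}$. Choose $e\in F$ with no other member of $F$ between it and the central triangle. Then $H^*\cup F\to H^*\cup(F-e)$. Repeating this reduces $H^*\cup F$ to $H^*$. ∎

### 4.2 An inequality for binary trees

For a binary tree $t$ with left and right branches $t_L,t_R$, put $Y=Z_x(t_L)Z_x(t_R)$ and define
$$Z_x(t)=x+Y,\qquad A_x(t)=\frac{Y}{x+Y}\bigl(x+A_x(t_L)+A_x(t_R)\bigr).$$
For the empty tree, $Z_x=1$ and $A_x=0$.

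**Lemma 7.** *For each row $(x,\kappa,\theta)$ of the table below, every binary tree satisfies*
$$\log Z_x(t)-\theta A_x(t)\le\kappa.$$

*Proof.* The empty tree satisfies the bound. For a single node, a two-node tree, and a root with two leaves (a *cherry*), the pairs $(Z_x,A_x)$ are
$$\Bigl(1+x,\ \frac{x}{1+x}\Bigr),\quad\Bigl(1+2x,\ \frac{x(2+x)}{1+2x}\Bigr),\quad\Bigl(1+3x+x^2,\ \frac{x(1+x)(3+x)}{1+3x+x^2}\Bigr).$$

Any other tree has $j\in\{1,2\}$ nonempty branches and $Y\ge Y_j$, where $Y_1=1+2x$ and $Y_2=(1+x)(1+2x)$. By induction, $\log Z_x(t)-\theta A_x(t)$ is at most
$$F_j(Y)=\log(x+Y)-\frac{Y}{x+Y}\bigl(\theta x+\log Y-j\kappa\bigr).$$
For $Y\ge Y_j$ we have
$$F_j'(Y)=-\frac{x(\theta x+\log Y-j\kappa)}{(x+Y)^2}<0.$$
So it suffices to check five values in each row.

| $x$ | $\kappa$ | $\theta$ | one node | two nodes | cherry | $F_1(Y_1)$ | $F_2(Y_2)$ |
|---|---|---|---|---|---|---|---|
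| 1/2 | .089 | .967 | .0832 | .0888 | .0886 | .0462 | .0493 |
| 1/4 | .024 | 1.02 | .0192 | .0230 | .0232 | .0141 | .0165 |
| 1/6 | .009 | 1.03 | .0071 | .0088 | .0087 | .0052 | .0058 |

In each row all five are at most $\kappa$. ∎

### 4.3 Deleting a point

Let $\lambda=x/(1-x)$, and choose a plane graph $G$ on $S$ with probability proportional to $\lambda^{|G|}$. By (2), some interior point $p$ satisfies
$$\mathbb E\deg p\le6x+2(1-x)\beta(x).$$

The graph $G$ consists of $H=G-p$ and an arbitrary set of edges from $p$ to $X(H)$. Fix a class of Lemma 6, and let $t_1,t_2,t_3$ be the trees of $\tau_{H^*}$.

Under the weights $\lambda^{|H|}$, each diagonal of $\tau_{H^*}$ is present independently with probability $x$. An apex is visible from $p$ exactly when its base and the bases of all its ancestors are absent. Since $(1-x)(1+\lambda)=1$, the mean of $(1+\lambda)^{\#\text{visible apexes of }t}$ satisfies the recurrence for $Z_x(t)$. So reinserting $p$ multiplies the weight of the class by
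$$(1+\lambda)^3\prod_{i=1}^3 Z_x(t_i).$$

Under the weights $\lambda^{|G|}$, the apex of the root of $t_i$ is visible with probability $Y/(x+Y)$. Given this, the two branches are independent and follow the same law. Every visible point is joined to $p$ with probability $x$. Hence
$$\mathbb E(\deg p\mid\text{class})=3x+\sum_iA_x(t_i).$$

Now average over the class of $G-p$. By (1), Lemma 7 and Jensen's inequality,
$$\frac{h_{S-p}(x)}{h_S(x)}=\mathbb E\prod_i Z_x(t_i)^{-1}\ge\exp\bigl(-3\kappa-\theta(\mathbb E\deg p-3x)\bigr).$$
Therefore
$$R(x)\le3\kappa+\theta\bigl(3x+2(1-x)\beta(x)\bigr).$$
Substituting the three rows proves Proposition 2. ∎

## 5. Proof of Proposition 3

Throughout this section,
$$\alpha=\tfrac35,\qquad\gamma=\tfrac38,\qquad\eta=0.489,\qquad\mu=\log\tfrac52-\tfrac{12}{25}=0.43629\ldots,$$
$$\Lambda=3\alpha+\gamma\bigl(3-2\beta(1)\bigr)\ge1.8.$$

### 5.1 Reduction to a local estimate

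For a star $X$, let $r(X)$ be the number of reflex vertices of $P(X)$, and put
$$w(X)=1+\Lambda-\alpha(|X|-3)-\gamma\,r(X).$$

Let $X_p(T)$ be the set of neighbours of an interior point $p$ in a triangulation $T$. Then $\sum_p|X_p(T)|\le6n$.

If $q$ is a reflex vertex of $P(X_p(T))$, the quadrilateral around the edge $pq$ is reflex at $q$. A quadrilateral has at most one reflex vertex. So $\sum_pr(X_p(T))$ is at most the number of non-flippable edges, whose mean is $(3-2\beta(1))n$.

It follows that $w(X_p(T))$ has mean at least 1 over all $p$ and $T$. Fix $p$ such that
$$h_S(1)\le\sum_Tw(X_p(T)).\tag{4}$$

Replace the triangles at $p$ by $\tau(X_p(T))$. This is a bijection from triangulations $T$ of $S$ to pairs $(T',X)$, where $T'$ is a triangulation of $S-p$ and $X$ is a star with $\tau(X)\subseteq T'$.

Given $T'$, let $\Delta$ be its triangle containing $p$. Grow a tree from each side of $\Delta$ as follows. Accept the triangle of $T'$ beyond the current base if

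- its apex lies in the wedge of that base,
- its apex is outside the circumcircle of $\Delta$, and
- it satisfies (C2), in case it is a right child.

Then continue across its other two sides. Call the resulting trees $t_1,t_2,t_3$. By Lemma 5, **the stars $X$ with $\tau(X)\subseteq T'$ correspond exactly to the triples of subtrees of $t_1,t_2,t_3$.**

Let $\sigma(T')$ be the number of flippable sides of $\Delta$ that are not bad, minus the number of bad sides of $\Delta$. After a side of $\Delta$ is flipped, the new edge is a side of the new triangle containing $p$. Thus $\sum_{T'}\sigma(T')=0$. Define
$$V(T')=e^{-\Lambda}\sum_{X:\ \tau(X)\subseteq T'}w(X)\ -\ \eta\,\sigma(T').$$

**Claim.** *The average of $V(T')$ over all triangulations of $S-p$ is at most $2.236$.*

With (4), the Claim gives $h_S(1)\le2.236\,e^\Lambda h_{S-p}(1)$. Since $\log2.236+\Lambda<3.73-0.75\beta(1)$, this proves Proposition 3. The rest of the section proves the Claim.

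### 5.2 Single trees

Let $t$ be one of the three trees. Let $Z(t)$ be its number of subtrees, so that $Z(t)=1+Z(t_L)Z(t_R)$ when $t$ is nonempty.

The *cost* of a subtree is $\alpha$ times its size, plus $\gamma$ for each of its nodes that has a child in the subtree across a non-flippable edge. The apex of each such node is a reflex vertex of $P(X)$.

The *reduced cost* is $\alpha$ times the size, plus $\gamma$ for each right child in the subtree. By (C2), it is at most the cost. Put
$$D(t)=\log Z(t)-\text{mean cost},\qquad D_0(t)=\log Z(t)-\text{mean reduced cost}.$$
Then $D\le D_0$, and $D_0$ depends only on the shape of $t$.

A *left path* is a binary tree with no right children. For $k\in\{2,3\}$ and $j\in\{1,2,3\}$, let $E_{kj}$ be the shape whose left and right branches are left paths with $k-1$ and $j-1$ nodes. It has $kj+1$ subtrees, of total reduced cost
$$C=\alpha\,kj(k+j)/2+\gamma\,k(j-1).$$

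| shape | $E_{21}$ | $E_{31}$ | $E_{22}$ | $E_{32}$ | $E_{23}$ | $E_{33}$ |
|---|---|---|---|---|---|---|
| $Z$ | 3 | 4 | 5 | 7 | 7 | 10 |
| $C$ | 1.8 | 3.6 | 5.55 | 10.125 | 10.5 | 18.45 |
| $D_0$ | .4987 | .4863 | .4995 | .4995 | .4460 | .4576 |

The *spine* of $E_{kj}$ consists of its root and its left branch. Call $t$ *special* if it has one of these six shapes and all edges between consecutive spine triangles are flippable.

**Lemma 8.** *If $t$ is not special, then $D(t)\le\mu$.*

*Proof.* We first show by induction that $D_0\le\mu$ for every shape other than the $E_{kj}$. The empty tree has $D_0=0$. A single node has $D_0=\log2-0.3<0.3932$.

For a larger tree, write $Z_L=Z(t_L)$, $Z_R=Z(t_R)$ and $Y=Z_LZ_R$. Conditioning on the subtree being nonempty gives
$$D_0(t)=\Phi(Y,s):=\log(Y+1)-\frac{Y}{Y+1}(\alpha+\log Y-s),$$
where
$$s=D_0(t_L)+\bigl[D_0(t_R)-\gamma(1-1/Z_R)\bigr].$$

By induction and the table, both branches have $D_0\le\frac12$. So the bracket is at most $0$, $0.206$, $0.25$, $0.219$ when $Z_R=1$, $Z_R=2$, $Z_R=3$, $Z_R\ge4$, respectively.

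The function $\Phi$ increases in $s$. Its derivative in $Y$ is $-(\alpha+\log Y-s)/(Y+1)^2$, which is negative for $Y\ge2$ and $s\le0.75$. The following cases are exhaustive.

- **$Z_L=1$.** Then $D_0\le\Phi(2,0.25)<0.404$.
- **$Z_R=1$ and $Z_L\ge4$.** Then $D_0\le\Phi(4,0.5)<0.421$.
- **$Z_L\in\{2,3\}$ and $Z_R\le3$.** The shape arises from some $E_{kj}$ by turning at least one two-node branch to the right. This lowers $s$ by at least $\gamma/3$, and $Y\ge3$. So $D_0\le\frac12-\gamma/4<0.407$.
- **$Z_L,Z_R\ge2$, and one of them is at least 4.** There are three subcases.
  - If $Y=8$, then $s\le\max(0.487+0.206,\ 0.394+0.219)$, and $\Phi(8,0.693)<0.432$.
  - If $Y=10$, then $D_0\le\Phi(10,0.72)<0.414$.
  - Otherwise $Y\ge12$, and $D_0\le\Phi(12,0.75)<0.410$.

Now suppose $t$ has shape $E_{kj}$ and a non-flippable spine edge. If this edge is at the root, then the $k-1$ subtrees that contain the left child and no right child each cost an extra $\gamma$. Otherwise the $j$ subtrees that contain the whole spine do. Hence
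$$D(t)\le D_0(t)-\gamma\,\frac{\min(k-1,j)}{kj+1},$$
which is below $0.425$ in all six cases. ∎

### 5.3 Grouping the special trees

Suppose the tree on the side $ab$ of $\Delta=abc$ is special, of shape $E_{kj}$. Its spine triangles are
$$(a,d_k,b),\ (a,d_{k-1},d_k),\ \dots,\ (a,d_1,d_2).$$
The polygon $a,d_1,\dots,d_k,b$ is convex. Indeed, the spine edges are flippable, and all the $d_i$ lie on one side of the line $ab$.

*Rotate* this tree by flipping $ad_k$ to $d_{k-1}b$ in $T'$. The new root is $(a,d_{k-1},b)$. Its would-be right child $(d_{k-1},d_k,b)$ violates (C2), and nothing changes beyond $ad_{k-1}$. So the new tree is a single node if $k=2$, and is special of shape $E_{21}$ if $k=3$.

Rotation is injective, since it is undone by flipping the right side of the new root. Rotations at one side therefore link the configurations there into disjoint chains
$$E_{2j}\to\text{single node},\qquad E_{3j}\to E_{21}\to\text{single node}.$$
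Call each maximal chain a *group*. Every remaining configuration is a group by itself, and its tree is not special.

Given $\Delta$, the tree on a side depends only on the triangles contained in the wedge of that side. A rotation changes only such triangles. Rotations at different sides are therefore independent. **The triangulations $T'$ are thus partitioned into classes, each a product of three groups.**

Consider a group with $N$ members and nonempty trees. Let $Z$ be the number of pairs (member, subtree), and let $W$ be their mean cost. Put
$$D=\log(Z/N)-W,\qquad f=1-N/Z.$$
Here $f$ is the fraction of pairs whose subtree is nonempty.

**Lemma 9.** *Either $D\le\mu$ and $f\ge3/5$, or $D\le\mu-\gamma/10$ and $f=1/2$.*

*Proof.* A single node by itself has $f=1/2$ and $D<0.3932<\mu-\gamma/10$. Every other one-member group has $f\ge2/3$, and Lemma 8 applies.

For the chains, add the entries of the table in §5.2, with $Z=2$ and $C=0.6$ for the single node. Then $D\le\log(Z/N)-C/Z$.

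| first member | $E_{21}$ | $E_{31}$ | $E_{22}$ | $E_{32}$ | $E_{23}$ | $E_{33}$ |
|---|---|---|---|---|---|---|
| $N$ | 2 | 3 | 2 | 3 | 2 | 3 |
| $Z$ | 5 | 9 | 7 | 12 | 9 | 15 |
| $C$ | 2.4 | 6 | 6.15 | 12.525 | 11.1 | 20.85 |
| bound on $D$ | $\mu$ | .432 | .375 | .343 | .271 | .220 |

In every column $N/Z\le2/5$. ∎

### 5.4 Reflex vertices of the central triangle

Consider a group with nonempty trees on the side $ab$. Let $y^a$ be the fraction of its members in which $\Delta$ and the root triangle form a quadrilateral reflex at $a$. Define $y^b$ likewise. Then $y=y^a+y^b$ is the fraction of members in which $ab$ is not flippable.

**Lemma 10.** *For a uniformly random pair (member, subtree), the union of $\Delta$ and the subtree is reflex at $a$ with probability at least $fy^a$. It is reflex at $b$ with probability at least $fy^b$.*

*Proof.* This is clear for a one-member group. In a chain, number the members $i=1,\dots,k$ so that member $i$ has root $(a,d_i,b)$, and let $E_{kj}$ be the shape of member $k$. By convexity, $\angle bad_i$ decreases with $i$ and $\angle abd_i$ increases with $i$.

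The members counted by $y^b$ therefore form a final segment. Every nonempty subtree of such a member makes $b$ reflex. The numbers of nonempty subtrees of the members are $1,\dots,k-1,kj$, an increasing sequence. So this final segment carries at least a fraction $y^b$ of the nonempty pairs.

The members counted by $y^a$ form an initial segment. A nonempty pair makes $a$ reflex whenever its deepest spine apex $d_i$ has its index in that segment. Exactly $k-i+j$ pairs have deepest spine apex $d_i$, and this number decreases with $i$. So the initial segment accounts for at least a fraction $y^a$ of the nonempty pairs. ∎

Fix a class, and choose a pair $(T',X)$ in it uniformly. The choices on the three sides are independent. Index the groups by $i=1,2,3$, and put $f_i=y_i=0$ when the tree is empty. For $\xi\in[0,1]^3$ define
$$\rho(\xi)=\xi_1+\xi_2+\xi_3-\max_{i<j}\xi_i\xi_j.$$

We show that the expected number $\bar r$ of vertices of $\Delta$ that are reflex in $P(X)$ satisfies
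$$\bar r\ge\rho(f_1y_1,f_2y_2,f_3y_3).\tag{5}$$

Lemma 10 splits each amount $f_iy_i$ between the two ends of side $i$. By independence, a vertex receiving amounts $u$ and $u'$ is reflex with probability at least $u+u'-uu'$. The sum of the three products $uu'$ is affine in each split. It is therefore largest when each side sends its whole amount to one end, and then at most one product is nonzero. This proves (5).

### 5.5 Proof of the Claim

We bound the average $\bar V$ of $V$ on each class. Let $I$ be the set of sides with nonempty trees, and let $m=|I|$.

If $m=0$, then $\bar V\le(1+\Lambda)e^{-\Lambda}+3\eta<1.94$.

Suppose $m\ge1$. The average number of stars per triangulation in the class is $\prod_{i\in I}Z_i/N_i$. Their mean weight is at most
$$1+\Lambda-\sum_{i\in I}W_i-\gamma\bar r\ \le\ \exp\Bigl(\Lambda-\sum_{i\in I}W_i-\gamma\bar r\Bigr).$$
A side with a nonempty tree is never bad, so it contributes $1-y_i$ to the average of $\sigma$. Every other side contributes at least $-1$. Hence
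$$\bar V\le\exp\Bigl(\sum_{i\in I}D_i-\gamma\bar r\Bigr)+\eta\Bigl(3-2m+\sum_{i\in I}y_i\Bigr).$$

The function $\rho$ is nondecreasing and 1-Lipschitz in each coordinate. Replacing $f_iy_i$ by $\frac35y_i$ does not increase it when $f_i\ge3/5$, and increases it by at most $1/10$ when $f_i=1/2$. So (5) and Lemma 9 give
$$\bar V\le\exp\Bigl(m\mu-\gamma\rho\bigl(\tfrac35y_1,\tfrac35y_2,\tfrac35y_3\bigr)\Bigr)+\eta\Bigl(3-2m+\sum_{i\in I}y_i\Bigr).$$

The right side is convex in each $y_i$ separately, so we may assume that every $y_i$ is 0 or 1. If $\ell=0,1,2,3$ of them equal 1, then $\rho=0,\ 0.6,\ 0.84,\ 1.44$, respectively. The resulting values are:

| | $\ell=0$ | $\ell=1$ | $\ell=2$ | $\ell=3$ |
|---|---|---|---|---|
| $m=1$ | 2.036 | 2.214 | | |
| $m=2$ | 1.905 | 1.911 | 2.2355 | |
| $m=3$ | 2.2351 | 1.979 | 2.213 | 2.158 |

All are below $2.236$. This proves the Claim and Proposition 3, and completes the proof of Theorem 4. ∎

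## 6. Proof of Theorem 1

Let $S_0$ be the given set of $n$ points. Perturb it without changing the orientation of any triple, and add an enclosing triangle, to obtain a framed set $S$.

**Triangulations.** Distinct triangulations of $S_0$ extend to distinct triangulations of $S$. So there are at most $h_S(1)\le22.3^n$.

**Plane graphs.** By (1) with $\lambda=1$, there are at most $8^nh_S(\frac12)\le100^n$.

**Forests.** By (1) with $\lambda=1/5$, the number of plane graphs with at most $n$ edges is at most
$$5^n(6/5)^{3n}h_S(\tfrac16)\le48.384^n.$$

For the last two families, assign each graph $G$ to the unique triangulation $T$ of $S$ with $B(T)\subseteq G\subseteq T$. Fix a triangulation $T$ to which some graph of the family is assigned. Write $B=B(T)$ and $k=n-|B|$.

**Spanning trees.** Here $B$ is a forest on $S_0$. Contracting it in $T[S_0]$ leaves a connected multigraph with $k$ vertices and at most $2n+k$ edges. A spanning tree is determined by choosing, at each non-root vertex, its edge towards a fixed root. By the AM–GM inequality, there are at most $(2+4n/k)^k$ spanning trees.

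Write this as $6^kz^k$, where $z=\frac13+\frac{2n}{3k}$. We have $\log z\le\log2.35-1+z/2.35$ and $\log2.35+1/7.05<1$. Therefore $k\log z\le2n/7.05$. Summing over $T$ gives at most
$$\bigl(6e^{2/7.05}\bigr)^nh_S(\tfrac16)\le44.7^n.$$

**Spanning cycles.** We use the known fact that a simple planar graph on $N$ vertices has at most $6^{N/4}$ perfect matchings (see [3, 13]). It follows from Kasteleyn's theorem and Hadamard's inequality.

Only one triangulation has $B=\emptyset$, and it contains at most $8^n$ cycles. We show that every other $T$ is assigned at most $4^k$ cycles. This is clear if $k=0$.

Otherwise $B$ consists of $j\ge1$ disjoint nontrivial paths. Let $J$ be the set of their $2j$ ends, and let $Q$ be the set of points of $S_0$ that they miss. With $i=|Q|$, we have $i+j=k$.

If a cycle $G$ is assigned to $T$, then $G-B$ consists of $j$ disjoint paths, with ends $J$ and inner vertices $Q$. Colour the edges of each path alternately red and blue. Let $U\subseteq J$ be the set of ends that meet a blue edge, and give the colouring weight $z^{|U|}$, where now $z=0.35$.

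The two colourings of a path have total weight $1+z^2$ if its length is odd, and $2z$ if its length is even. At most $i$ paths have even length. So the colourings of $G$ have total weight at least
$$(1+z^2)^j\Bigl(\frac{2z}{1+z^2}\Bigr)^i.$$

For fixed $U$, the two colour classes are perfect matchings of $T[Q\cup U]$ and $T[Q\cup(J\setminus U)]$, and they determine $G$. There are at most $6^{(i+j)/2}$ such pairs. Summing over $U$, all colourings of all the cycles have total weight at most $6^{k/2}(1+z)^{2j}$.

The number of cycles assigned to $T$ is therefore at most
$$6^{k/2}\Bigl(\frac{(1+z)^2}{1+z^2}\Bigr)^j\Bigl(\frac{1+z^2}{2z}\Bigr)^i\le\bigl(1.624\sqrt6\bigr)^k\le4^k.$$
Summing over $T$ gives at most $4^nh_S(\frac14)+8^n\le29.6^n+8^n$ spanning cycles. ∎
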